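\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\alg}{\mathcal A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Robust Turnstile Streaming Against Adversaries\\with Any Amount of Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ben-Eliezer, Onak, and Silwal showed that an order-invariant streaming algorithm using $M$ bits can be made robust against adversaries with $k$ bits of memory in space roughly $2^kM$. They asked whether the exponential dependence on $k$ is necessary.

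We remove the dependence on $k$ altogether. Every order-invariant algorithm for a numerical estimation problem, and in particular every linear sketch, can be made robust against \emph{unbounded} adversaries in space $M^{5/2}$, up to polylogarithmic factors, with no loss in accuracy. Such guarantees were previously known for particular functions, and for norms with a loss in the approximation factor. For non-uniform algorithms, order invariance can be replaced by correctness on polynomially longer streams.

We also show that a polynomial loss is unavoidable. There is a function with an $M$-bit linear sketch that requires $\Omega(M^2/\log M)$ bits even against deterministic adversaries with $O(\log M)$ bits of memory. Thus the factor $2^k$ can be traded for a polynomial in $M$, but it cannot simply be replaced by $2^{o(k)}$.
\end{abstract}

\section{Introduction}

A streaming algorithm is \emph{adversarially robust} if it remains correct when each update is chosen after seeing its earlier outputs~\cite{BJWY22}. We study turnstile streams, which consist of $m$ insertions and deletions over a universe of size $n$. The standard oblivious algorithms for such streams are linear sketches, and an adaptive adversary can break these by learning about their randomness.

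Ben-Eliezer, Onak, and Silwal~\cite{BOS25} proposed limiting the adversary's memory to the latest output and $k$ further bits. Their main theorem~\cite[Theorem~1.3]{BOS25} applies to any function $f$ with range in $\{0\}\cup[1,\alpha]$. If an order-invariant oblivious algorithm computes a $(1+\eps/3)$-approximation to $f$ in $M$ bits, then a $(1+\eps)$-approximation can be maintained against such adversaries in
\begin{equation}\label{eq:bos}
M\cdot O\bigl(2^k\eps^{-1}\log\alpha\cdot\log m\bigr)
\end{equation}
bits. Their main open problem~\cite[Question~7.1]{BOS25} is whether the dependence on $k$ can be made polynomial.

Since then, several specific problems have been solved against unbounded adversaries. Gribelyuk, Lin, Woodruff, Yu, and Zhou obtained space $\poly(1/\eps,\log n)$ for $F_2$~\cite{GLWYZ26a}, and then for $F_p$ with $p\in[0,2]$, entropy, and related functions~\cite{GLWYZ26b}. With Lyu and Majid, they improved the bound for $F_2$ to $\eps^{-2}\polylog n$~\cite{GLLMWYZ26}. These algorithms rely on the geometry of the function being estimated. The closest general statement that we know is the \emph{weak equivalence theorem} of~\cite{GLWYZ26b}: a \emph{norm} with an $M$-bit linear sketch of approximation factor $D$ has a robust algorithm, using advice, with space $\poly(M,\log n)$ and approximation factor $O(MD)$. On the other hand, when the answer may depend on the order of the updates, robustness can cost exponentially more space~\cite{KMNS21}. This leaves the following question.

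\begin{quote}
\centering
\emph{Can every function that has a small sketch be tracked robustly,\\ to the same accuracy, in comparably small space?}
\end{quote}

\subsection{Our Results}

\paragraph{Robustness at polynomial cost.}
The answer is yes if ``comparably'' allows a polynomial.

\begin{theorem}[Unbounded adversaries; informal version of Theorem~\ref{thm:main}]\label{thm:main-informal}
Suppose that an order-invariant oblivious algorithm approximates a function $f$ using $M$ bits. Then $f$ can be tracked to the same accuracy against every adaptive adversary, with probability $1-\delta$, using $O(M^{5/2}\log^8(mM/\delta))$ bits.
\end{theorem}

Nothing is assumed about $f$, and the overhead does not involve $k$, $\alpha$, or $\eps$. For polylogarithmic $M$, the bound is polylogarithmic for every $k$, whereas \eqref{eq:bos} is polylogarithmic only for $k=O(\log\log m)$. In general it improves on \eqref{eq:bos} once $2^k$ exceeds $M^{3/2}$ by a polylogarithmic factor.

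The algorithm learns the state of the oblivious algorithm, rather than the frequency vector. Fresh randomness is of little use in the middle of a stream, since a new copy of the sketch has missed the prefix. What it has missed, however, is only $M$ bits per random seed. We learn these bits for all seeds at once, as in private multiplicative weights~\cite{HR10}, with about $M$ corrections supplied by older copies. The hypothesis is exponentially large, but its restriction to one seed is determined by about $M$ snapshots of the sketch. Differential privacy lets about $\sqrt M$ seeds withstand $M$ corrections. The product of these two quantities and the sketch size is $M^{5/2}$.

The hierarchy of learners, each checked by an older one, comes from~\cite{GLWYZ26a}. Correcting \emph{both} of two disagreeing neighbors, with unequal step sizes and a shared potential, is an idea of~\cite{GLLMWYZ26}, where it is used to reweight samples in adaptive data analysis. Privacy was introduced to robust streaming in~\cite{HKMMS20}. Our contribution is the learner over sketch states, its small-space representation, and the resulting black-box reduction.

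\paragraph{The cost cannot be linear.}
One would like to keep the linear dependence on $M$ in \eqref{eq:bos} and replace only $2^k$ by $\poly(k)$. This is impossible.

\begin{theorem}[Low-memory adversaries; informal version of Theorem~\ref{thm:lower}]
There is a function with range in $[1,2]$ and an $O(M)$-bit linear sketch, on streams of length $\poly(M)$, that requires $\Omega(M^2/\log M)$ bits against deterministic adversaries with $k=O(\log M)$ bits of memory.
\end{theorem}

The lower bound holds for all algorithms. It rules out any general bound of the form $M^{2-c}\,2^{o(k)}\polylog m$ with $c>0$. Together, the two theorems answer Question~7.1 of~\cite{BOS25} for order-invariant algorithms: the factor $2^{\Omega(k)}$ can be avoided, but only by giving up linearity in $M$.

As in~\cite{KMNS21,DSWZ23}, the proof combines encryption with a fingerprinting attack in the style of~\cite{HU14,SU15}. We use Raz's parity-based encryption~\cite{Raz16}, which an order-invariant sketch can decrypt. The adversary needs little memory because it keeps its records in the stream and makes the algorithm read them back.

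\paragraph{Dropping order invariance.}
Turnstile algorithms for polynomially long streams can be converted into linear sketches~\cite{HLY19,JLY26}. Consequently, a non-uniform version of Theorem~\ref{thm:main-informal} holds for every oblivious algorithm that works on streams of length $\poly(m,n,M)$ (Corollary~\ref{cor:general}).

\medskip
We do not determine the optimal exponent of $M$, which lies between $2$ and $5/2$. Our algorithm is efficient in space only, as its running time is exponential in $M$.

\section{Preliminaries}

A stream is a sequence of at most $m\ge2$ updates in $[n]\times\{-1,1\}$. We write $v(u)\in\Z^n$ for the frequency vector of a stream $u$, and $v^{(t)}$ for the frequency vector after $t$ updates of the input. Logarithms are binary unless written $\ln$.

\begin{definition}[Order-invariant algorithms]
An oblivious algorithm $\alg$ draws a uniformly random seed $\rho$. Given $\rho$, it is an automaton with an initial state, a transition function, and an output function $\mathrm{out}_\rho$. It \emph{uses $M$ bits} if the seed, the state, one update, the output, and the workspace each fit in $M$ bits. It is \emph{order invariant} if, for every $\rho$, the state after a stream $u$ of length at most $m$ depends only on $v(u)$. We denote this state by $\sigma_\rho(v(u))$.
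\end{definition}

We identify outputs with the integers $0,\dots,2^M-1$ in an order-preserving way, as is possible for fixed-point and floating-point formats.

\begin{definition}[Interval problems]
An \emph{interval problem} assigns to each frequency vector $v$ a nonempty interval $I(v)$ of correct outputs.
\end{definition}

The main example is the \emph{$(f,\eps)$-estimation problem}, in which $y$ is correct if $f(v)\le y<(1+\eps)f(v)$ or $y=f(v)=0$. Additive approximation and promise decision problems are also interval problems.

\begin{definition}[Adversaries]
In each of $m$ rounds, the adversary sends an update and the algorithm returns an output. The algorithm \emph{succeeds} if all outputs are correct. An \emph{unbounded} adversary may use the entire history. A \emph{$k$-bit} adversary~\cite{BOS25} computes its next update and its next memory state as an arbitrary function of the latest output, its $k$-bit memory, and (unless it is deterministic) fresh random bits.
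\end{definition}

We need two tools. The first combines the sparse vector technique with the generalization property of differential privacy. Appendix~\ref{app:missing} derives it from the standard statements.

\begin{lemma}[Monitors]\label{lem:monitor}
Let $\beta,\gamma\in(0,1/2)$ and $1\le L\le N$. There is a mechanism, called a \emph{monitor}, that holds
\[
r=O\bigl(\gamma^{-2}\sqrt L\,\log^{3/2}(N/(\beta\gamma))\bigr)
\]
independent seeds and has the following properties. It receives up to $N$ tests $(g,\theta)$, where $g$ maps seeds to $[-1,1]$, and each test may depend on the previous answers. It answers each test with $\top$ or $\bot$, and stops after the $L$-th $\top$. With probability at least $1-\beta$, every answer $\top$ satisfies $\E_\rho g(\rho)>\theta$ and every answer $\bot$ satisfies $\E_\rho g(\rho)<\theta+\gamma$. The monitor needs only the average of $g$ over its seeds, to $O(\log(Nr/\beta))$ bits, and a comparable amount of additional memory.
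\end{lemma}

The second tool merges states. For a linear sketch this is just addition. In general we use Savitch's algorithm, as Feldman et al.~\cite{FMSSS10} did for a similar purpose.

\begin{lemma}[Merging]\label{lem:merge}
Let $\alg$ be order invariant and use $M$ bits. Given $\rho$, a length $\ell\le m$, and any $s,z\in\{0,1\}^M$, one can compute in space $O(M\log m)$ a state $s\oplus z$ with the following property. If $s=\sigma_\rho(v)$ with $\|v\|_1\le m-\ell$, and $z=\sigma_\rho(v(u))$ for a stream $u$ of length $\ell$, then $s\oplus z=\sigma_\rho(v+v(u))$.
\end{lemma}

\begin{proof}
Return the first $s'$ such that some stream $u'$ of length $\ell$ takes the initial state to $z$ and also takes $s$ to $s'$. If there is none, return $s$. This is a reachability question on pairs of states, which Savitch's algorithm decides in space $O(M\log m)$.

Under the hypothesis, $u$ itself is a witness for some $s'$. For any witness $u'$ we have $s'=\sigma_\rho(v+v(u'))$. By order invariance, this is the state obtained by reading $u'$ first and then a shortest stream for $v$. Since $u'$ and $u$ both lead to $z$, it equals $\sigma_\rho(v(u)+v)$.
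\end{proof}

\section{Unbounded Adversaries}

\begin{theorem}\label{thm:main}
Let $\alg$ be an order-invariant oblivious algorithm that uses $M$ bits and solves an interval problem with probability at least $2/3$ on every stream of length at most $m$. For every $\delta\in(0,1/2)$, there is an algorithm for the same problem that uses $O(M^{5/2}\log^8(mM/\delta))$ bits and succeeds with probability at least $1-\delta$ against every unbounded adversary.
\end{theorem}

We first prove a statement that does not refer to the problem being solved. A \emph{query} is a predicate $\varphi(\rho,s)\in\{0,1\}$ that has an $O(M)$-bit description and can be evaluated in space $O(M)$. The \emph{value} of a query asked at time $t$ is
\[
\varphi^*=\Pr_\rho\bigl[\varphi(\rho,\sigma_\rho(v^{(t)}))=1\bigr].
\]

\begin{lemma}\label{lem:queries}
Let $\alg$ be order invariant and use $M$ bits, and let $Q\ge m$. There is an algorithm using $O(M^{5/2}\log^8(QM/\delta))$ bits that processes $m$ updates interleaved with $Q$ queries, all chosen adaptively. With probability at least $1-\delta$, it answers $1$ to every query of value at least $2/3$ and $0$ to every query of value at most $1/3$.
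\end{lemma}

\subsection{The Algorithm}

Set
\[
H=\lceil\log Q\rceil,\qquad \gamma=\frac1{18H},\qquad L=\frac{12M}{\gamma^2},\qquad N=4(H+1)2^HL,\qquad \beta=\frac\delta N.
\]

\paragraph{Levels.}
There are levels $0,1,\dots,H$. Each goes through a sequence of \emph{lives}, the first of which begins at time $0$. The current life of level $j$ has:
\begin{itemize}
\item a birth time $b_j$;
\item a \emph{hypothesis}, consisting of a distribution $D_j(\cdot\mid\rho)$ on $\{0,1\}^M$ for every seed $\rho$;
\item its own monitor from Lemma~\ref{lem:monitor}, with seeds drawn at birth;
\item a counter called its \emph{load}, initially zero.
\end{itemize}
The hypothesis is a guess at the state $s_j^*(\rho)=\sigma_\rho(v^{(b_j)})$. Level $0$ has a single life, and $D_0(\cdot\mid\rho)$ is always the point mass at the initial state. For $j\ge1$, the hypothesis is uniform at birth. To \emph{restart from $j$} is to begin new lives at levels $j,\dots,H$. Thus each life of level $j+1$ is contained in a life of level $j$. We treat the hypotheses as mathematical objects for now, and describe their storage in Claim~\ref{claim:space}.

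Let $\psi$ be a query at time $t$, and let $z_j(\rho)$ be the state of $\alg$ with seed $\rho$ after reading only updates $b_j+1,\dots,t$. Using Lemma~\ref{lem:merge} with $\ell=t-b_j$, define
\[
\psi_j(\rho,s)=\psi\bigl(\rho,s\oplus z_j(\rho)\bigr),\qquad
V_j(\psi;\rho)=\sum_sD_j(s\mid\rho)\,\psi_j(\rho,s),\qquad
V_j(\psi)=\E_\rho V_j(\psi;\rho).
\]
We call $V_j(\psi)$ the \emph{prediction} of level $j$. By Lemma~\ref{lem:merge},
\begin{equation}\label{eq:truth}
\E_\rho\,\psi_j(\rho,s_j^*(\rho))=\psi^*\quad\text{for every }j,\qquad\text{and in particular}\quad V_0(\psi)=\psi^*.
\end{equation}

\paragraph{Answering a query $\varphi$.}
\begin{enumerate}
\item \textbf{Scan.} For $j=1,\dots,H$ and $\psi\in\{\varphi,1-\varphi\}$, give the monitor of level $j-1$ the test
\[
g(\rho)=V_{j-1}(\psi;\rho)-V_j(\psi;\rho),\qquad\theta=\gamma.
\]
At the first $\top$, go to step 2 with the current $j$ and $\psi$. If all answers are $\bot$, go to step 3.

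\item \textbf{Correction of type $j$.} Multiply $D_j(s\mid\rho)$ by $(1+\gamma)^{2\psi_j(\rho,s)}$. If $j\ge2$, also multiply $D_{j-1}(s\mid\rho)$ by $(1+\gamma)^{-\psi_{j-1}(\rho,s)}$. Renormalize separately for each $\rho$. Add one to the loads of levels $j-1$ and $j$.

Give up if the load of level $0$ has reached $L$, or if there have been $2^HL$ corrections in total. Otherwise, if some level has load $L$, restart from the smallest such level. Return to step 1.

\item \textbf{Answer.} Give the monitor of level $H$ the test $g(\rho)=V_H(\varphi;\rho)$, $\theta=1/2$. Answer $1$ on $\top$ and $0$ on $\bot$. Restart from $H$.
\end{enumerate}

\subsection{Analysis}

\begin{claim}\label{claim:monitors}
With probability at least $1-\delta$, all answers of all monitors satisfy the guarantee of Lemma~\ref{lem:monitor}.
\end{claim}

\begin{proof}
There are at most $Q+2^HL\le2^{H+1}L$ scans, each followed by at most one restart. Hence at most $N$ monitors are created, and each receives at most $N$ tests. Every $\top$ returned in step 1 adds to the load of the monitor's level, and a monitor of level $H$ receives at most one test. So no monitor is used after its $L$-th $\top$.

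Birth times, hypotheses, and tests are determined by the updates, the queries, and the monitors' answers. Therefore, from the viewpoint of one monitor, the adversary and the rest of the algorithm form a single party that learns about its seeds only through its answers. Condition on the history up to the monitor's birth and apply Lemma~\ref{lem:monitor}. A union bound over the monitors finishes the proof.
\end{proof}

We assume this event from now on. The next claim is the heart of the argument. Although level $H$ is replaced after every query, only $O(L)$ corrections ever reach level $0$.

\begin{claim}\label{claim:potential}
Let $c_j$ be the number of corrections of type $j$ so far. At all times, $U:=\sum_{j=1}^H2^{-j}c_j\le L/3$. In particular, the algorithm never gives up.
\end{claim}

\begin{proof}
Define
\[
\Phi_j=\E_\rho\bigl[-\ln D_j(s_j^*(\rho)\mid\rho)\bigr]\ge0,\qquad\Phi=\sum_{j=1}^H2^{-j}\Phi_j.
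\]
Stream updates do not change $\Phi$. At birth $\Phi_j=M\ln2$, so a birth at level $j$ adds at most $2^{-j}M$ to $\Phi$.

Suppose that $D_j$ is multiplied by $e^{a\psi_j}$ and renormalized. By \eqref{eq:truth} and Hoeffding's lemma, $\Phi_j$ changes by
\[
-a\psi^*+\E_\rho\ln\sum_sD_j(s\mid\rho)e^{a\psi_j(\rho,s)}\le a\bigl(V_j(\psi)-\psi^*\bigr)+a^2/8.
\]
Let $\eta=\ln(1+\gamma)\in[4\gamma/5,\gamma]$. A correction of type $j$ uses $a=2\eta$ at level $j$ and $a=-\eta$ at level $j-1$. It therefore changes $\Phi$ by at most
\begin{multline*}
2^{-j}\Bigl(2\eta\bigl(V_j(\psi)-\psi^*\bigr)+\frac{\eta^2}2\Bigr)+2^{-j+1}\Bigl(-\eta\bigl(V_{j-1}(\psi)-\psi^*\bigr)+\frac{\eta^2}8\Bigr)\\
=2^{-j}\Bigl(-2\eta\bigl(V_{j-1}(\psi)-V_j(\psi)\bigr)+\frac{3\eta^2}4\Bigr)\le-2^{-j}\gamma^2.
\end{multline*}
The true value $\psi^*$ cancels, and the last step uses $V_{j-1}(\psi)-V_j(\psi)>\gamma$. The bound also holds for $j=1$: level $0$ does not change, and the term written for it is nonnegative because $V_0(\psi)=\psi^*$.

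Let $n_j$ be the number of lives of level $j$ so far, including the current one. Since $\Phi\ge0$,
\begin{equation}\label{eq:potential}
\gamma^2U\le M\sum_{j=1}^H2^{-j}n_j.
\end{equation}
Let $x_i$ be the number of restarts from $i$ made in step 2. Each ends a life of level $i$ with load $L$, so $x_i\le(c_i+c_{i+1})/L$, where $c_{H+1}=0$. Also,
\[
n_j\le1+\sum_{i\le j}x_i+Q\cdot\ind[j=H].
\]
Using $2^H\ge Q$ and $\sum_i2^{-i}(c_i+c_{i+1})\le3U$, we obtain
\[
\sum_{j=1}^H2^{-j}n_j\le2+2\sum_{i=1}^H2^{-i}x_i\le2+\frac{6U}L.
\]
Substituting into \eqref{eq:potential} gives $\gamma^2U\le2M+\gamma^2U/2$, and hence $U\le4M/\gamma^2=L/3$. The load of level $0$ is thus $c_1\le2L/3$, and the total number of corrections is at most $2^HL/3$.
\end{proof}

\begin{claim}\label{claim:correct}
Every query is answered correctly.
\end{claim}

\begin{proof}
By Claim~\ref{claim:potential}, every query reaches step 3. Since $V_j(1-\varphi)=1-V_j(\varphi)$, the last scan shows that $|V_{j-1}(\varphi)-V_j(\varphi)|<2\gamma$ for every $j$. Hence $|V_H(\varphi)-\varphi^*|<2H\gamma$. As $(2H+1)\gamma\le1/6$, the answer $1$ implies $\varphi^*>1/3$, and the answer $0$ implies $\varphi^*<2/3$.
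\end{proof}

\begin{claim}\label{claim:space}
The algorithm can be implemented in $O(M^{5/2}\log^8(QM/\delta))$ bits.
\end{claim}

\begin{proof}
For each current life at a level $j\ge1$, we record the at most $L$ corrections that changed its hypothesis. A record consists of the query, the time, and the exponent ($2$ or $-1$).

The monitor of level $j$ needs to evaluate predictions only for levels $j$ and $j+1$, and only on its own seeds. For each such seed $\rho$ and each $i\in\{j,j+1\}$ with $i\le H$, we run a copy of $\alg$ from time $b_i$. This is possible because the monitor already exists at time $b_i$. The copy provides $z_i(\rho)$. Whenever a correction changes $D_i$, we save a snapshot of $z_i(\rho)$. The cost is $O(LM)$ bits per seed.

For $i\ge1$, the probability $D_i(s\mid\rho)$ is proportional to $(1+\gamma)^{a(s)}$, where $a(s)$ is an integer with $|a(s)|\le2L$. We compute $a(s)$ by merging $s$ with each snapshot and evaluating the recorded query. Enumerating all $s\in\{0,1\}^M$ then gives $V_i(\psi;\rho)$ as an exact rational number, in workspace $O(L\log(1/\gamma)+M\log m)$.

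Let $\Lambda=\log(QM/\delta)$. Each monitor has $r=O(H^3\sqrt M\Lambda^{3/2})$ seeds. The snapshots dominate the space, and take $O(H\cdot r\cdot LM)=O(M^{5/2}H^6\Lambda^{3/2})$ bits.
\end{proof}

These four claims prove Lemma~\ref{lem:queries}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:queries} with $Q=mM$ and the queries $\varphi_y(\rho,s)=\ind[\mathrm{out}_\rho(s)\le y]$. Let $I=I(v^{(t)})$. The value of $\varphi_y$ is at most $1/3$ if $y<\min I$, and at least $2/3$ if $y\ge\max I$.

After each update, perform a binary search starting from $y_-=-1$ and $y_+=2^M-1$. Query the midpoint, and assign it to $y_+$ if the answer is $1$ and to $y_-$ otherwise. Correct answers preserve $y_+\ge\min I$ and $y_-<\max I$. After $M$ queries we have $y_+=y_-+1$, so $y_+\in I$, and we output $y_+$.
\end{proof}

\subsection{Applications}

\paragraph{Moments and norms.}
Theorem~\ref{thm:main} recovers the $\poly(1/\eps,\log n)$ bounds of~\cite{GLWYZ26a,GLWYZ26b} for $F_p$ with $p\le2$ and $m=\poly(n)$. It also turns any $M$-bit linear sketch that $D$-approximates a norm into a robust algorithm with the same factor $D$. For $p>2$, there are linear sketches for $F_p$ of size $n^{1-2/p}\poly(1/\eps,\log(mn))$~\cite{AKO11}, which gives the following.

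\begin{corollary}
For fixed $p>2$, the $(F_p,\eps)$-estimation problem can be solved against unbounded adversaries, with probability $9/10$, in $n^{5/2-5/p}\poly(1/\eps,\log(mn))$ bits.
\end{corollary}

For constant $\eps$ and any polynomial stream length, this is sublinear in $n$ whenever $p<10/3$. We are not aware of an earlier sublinear $(1+\eps)$-approximation in that regime.

\paragraph{Arbitrary oblivious algorithms.}
Our algorithm accesses $\alg$ only through its initial state and its transition and output functions. Hence Theorem~\ref{thm:main} also holds for \emph{non-uniform} algorithms, in which these functions are arbitrary tables. Combining it with Lemma~\ref{lem:linearize} removes the order-invariance hypothesis.

\begin{corollary}\label{cor:general}
There is an absolute constant $C$ with the following property. Suppose that an oblivious algorithm with $M$-bit states and outputs solves an interval problem with probability $9/10$ on all streams of length at most $(mnM)^C$. Then a non-uniform algorithm with $M^{5/2}\polylog(mnM/\delta)$ bits solves it on streams of length $m$, with probability $1-\delta$, against every unbounded adversary.
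\end{corollary}

\section{Low-Memory Adversaries Can Force Quadratic Space}

\begin{theorem}\label{thm:lower}
For every sufficiently large $d$, there is a function $f:\Z^n\to[1,2]$, with $n\le d^2$, such that the following hold for $m=d^5$ and $k=\lceil\log m\rceil+2$.
\begin{enumerate}
\item For every $\eps\in(0,1)$, a linear sketch with $O(d/\eps^2)$ bits solves the $(f,\eps)$-estimation problem in the oblivious model with probability $9/10$.
\item Any algorithm that solves the $(f,1/2)$-estimation problem with probability $9/10$ against every deterministic $k$-bit adversary uses $\Omega(d^2/\log d)$ bits. This holds even if the algorithm is non-uniform and its random bits are not counted.
\end{enumerate}
\end{theorem}

\subsection{The Function and the Attack}

Let $N=\lfloor d/\log d\rfloor$. The frequency vector consists of a \emph{pointer} $\pi$, a dummy coordinate, and $N$ \emph{rows}. Row $i$ has an integer \emph{score} $w_i$, together with coordinates that are read modulo $2$ as
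\[
X_i\in\F_2^{4d},\qquad Z_i\in\F_2^{5d},\qquad y_i\in\F_2^d,\qquad b_i\in\F_2.
\]
Its \emph{key} $\kappa_i\in\F_2^d$ and its \emph{content} $c_i\in\{0,1\}$ are defined, modulo $2$, by
\[
\kappa_i[a]=\sum_{\ell=1}^{4d}Z_i[a+\ell]\,X_i[\ell]\quad(a\in[d]),\qquad c_i=b_i+\langle\kappa_i,y_i\rangle.
\]
The row is \emph{retired} if $w_i\ge400N$, and \emph{active} otherwise. Let
\[
f=\begin{cases}1+\ind[\text{row $\pi$ is retired}]&\text{if }\pi\in[N],\\[2pt]1+\frac1N\sum_ic_i&\text{otherwise.}\end{cases}
\]

For part 1, store the pointer and all scores, using $O(N\log m)=O(d)$ bits, and store $O(1/\eps^2)$ random rows. If $\pi\in[N]$, we know $f$ exactly. Otherwise, the sampled contents give $f$ to within $\eps/3$ with probability $9/10$, and we output this estimate plus $\eps/3$.

\paragraph{The attack.}
To \emph{write} a bit to a coordinate, the adversary increments that coordinate if the bit is $1$, and increments the dummy otherwise. It uses two operations.
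\begin{itemize}
\item \textbf{Read$(i)$:} raise the pointer to $i$, note whether the output is at least $3/2$, and lower the pointer to $0$. A correct output reveals whether row $i$ is retired.
\item \textbf{Send$(i,c)$:} draw a uniform $y\in\F_2^d$, write $y$ to $y_i$, and write $c+\langle\kappa_i,y\rangle$ to $b_i$. This adds $c$ to the content of row $i$, modulo $2$.
\end{itemize}
The adversary first writes uniformly random $X=(X_i)_i$, and then uniformly random $Z=(Z_i)_i$. It then performs $T=400N^3$ \emph{trials}, each as follows.
\begin{enumerate}
\item Draw a uniform ordering of the rows, a uniform $h\in[N]$, and a uniform bit $\xi$. Let $i^*$ be the $h$-th row in this ordering, and let $C$ be the set of its first $h-1+\xi$ rows.
\item For $i=1,\dots,N$, perform Read$(i)$ and then Send$(i,\ind[i\in C\text{ and $i$ is active}])$. Set $a=1$ if the last output is at least $3/2$, and $a=0$ otherwise.
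\item Repeat these Read and Send operations with fresh vectors $y$, keeping $a$ unchanged. This returns all contents to zero.
\item Perform Read$(i^*)$. If row $i^*$ is active, add $(2\xi-1)a$ to its score. If the score does not change, make a dummy update instead.
\end{enumerate}
The stream has length $O(TNd)\le m$, and we pad it with dummy updates. Once the random choices are fixed, the adversary needs to remember only the time, the result of the last Read, and $a$. So the attack is a distribution over deterministic $k$-bit adversaries.

\subsection{Analysis}

We first show that a small algorithm knows the keys of only a few rows. The partition below is the standard density-restoring one~\cite{GPW17}.

\begin{lemma}\label{lem:cells}
Let $W$ be an $S$-bit function of $X$. All but a $1/128$ fraction of the values of $X$ can be partitioned into cells with the following properties. Each cell has a set $K$ of at most $(S+7)/(2d)$ rows such that $W$ and $X_K$ are constant on the cell. Moreover, if $X$ is uniform in the cell and $Z$ is independent and uniform, then $(Z,(\kappa_i)_{i\notin K})$ is within total variation distance $2^{-\Omega(d)}$ of uniform.
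\end{lemma}

\begin{proof}
Start with a fiber $\Omega$ of $W$, and repeat the following while $\Omega$ has density at least $2^{-S-7}$. Take an inclusion-maximal $K$ for which some value $x_K$ satisfies $\Pr_{X\in\Omega}[X_K=x_K]\ge2^{-2d|K|}$; the empty set satisfies this condition. Remove the cell $\{X\in\Omega:X_K=x_K\}$ from $\Omega$. The probability in question is at most $2^{S+7-4d|K|}$, which bounds $|K|$. The leftovers of all fibers have total density at most $2^{-7}$.

By maximality, for every set $J$ of rows disjoint from $K$, each value of $X_J$ has probability at most $2^{-2d|J|}$ within the cell. Draw $X,X'$ independently from the cell, and use the same $Z$ for both. On each row where $X_i\ne X_i'$, the difference of the keys is a surjective linear function of $Z_i$. So these keys agree with probability $2^{-d}$, independently across rows. Let $N'=N-|K|$. Summing over the set $J$ of rows outside $K$ on which $X$ and $X'$ agree, all keys outside $K$ collide with probability at most
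\[
\sum_J2^{-2d|J|}\,2^{-d(N'-|J|)}=2^{-dN'}(1+2^{-d})^{N'}.
\]
By Cauchy--Schwarz, the distance from uniform is at most $\frac12\sqrt{(1+2^{-d})^N-1}$.
\end{proof}

The remaining keys cannot be learned later. The next lemma is a standard consequence of Raz's theorem, proved in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:raz}
There is a constant $c>0$ with the following property. A read-once branching program of width at most $2^{cd^2}$ distinguishes $\poly(d)$ samples $(y,\langle\kappa,y\rangle)$ from uniformly random samples with advantage at most $2^{-\Omega(d)}$. Here $\kappa$ and the vectors $y$ are independent and uniform in $\F_2^d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 2]
Suppose that an algorithm with $S\le Nd/2-7$ bits succeeds with probability $9/10$ against the attack. Fix its random bits so that this remains true. We may let the adversary use the true status of each row in place of the result of Read, since the two versions coincide until the first incorrect output.

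Let $G$ be the event that $a=0$ in every trial with $C=\emptyset$, and $a=1$ in every trial with $C=[N]$ and at least $N/2$ active rows. Success implies $G$.

\paragraph{Hiding most rows.}
Apply Lemma~\ref{lem:cells} to the algorithm's state $W$ after $X$ is written. Every cell has $|K|\le N/4$. Within a cell, both the state after $Z$ is written and the keys of the rows in $K$ are functions of $Z$. The trials depend on $X$ and $Z$ only through this state and the keys. So we may replace the keys outside $K$ by independent uniform keys, changing $\Pr[G]$ by $2^{-\Omega(d)}$.

Next, for one row $i\notin K$ at a time, replace the $2T$ bits $\langle\kappa_i,y\rangle$ used in Send by independent uniform bits. With all other randomness fixed, $G$ is decided by a read-once branching program that reads the $2T$ samples of row $i$. This program stores the algorithm's state, the scores, and $O(1)$ flags, which is $S+O(N\log d)=o(d^2)$ bits. By Lemma~\ref{lem:raz}, each replacement changes $\Pr[G]$ by $2^{-\Omega(d)}$.

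We can therefore fix a cell and a value of $Z$ such that $\Pr[G]\ge0.89$ in the modified experiment. In this experiment, Send writes uniformly random bits to every row outside $K$. All probabilities below refer to it.

\paragraph{Scores in $K$ drift upward.}
Condition on the history before a trial, and let $J$ be the set of active rows in $K$. The distribution of $a$ depends on the choices of step 1 only through $C\cap J$. Let $g_\ell$ be the probability that $a=1$ when $C$ is a uniformly random set of size $\ell$. A telescoping sum gives
\[
\E[(2\xi-1)a]=\frac1{2N}\sum_{h=1}^N(g_h-g_{h-1})=\frac{g_N-g_0}{2N}=\E\bigl[a\,\ind[C=[N]]-a\,\ind[C=\emptyset]\bigr],
\]
because each of the events $C=[N]$ and $C=\emptyset$ has probability $1/(2N)$.

Conditioned on $i^*=i$ for a row $i\notin J$, the bit $\xi$ is independent of $a$, so such rows contribute nothing to the left side. Hence the left side is the expected change of $\sum_{i\in K}w_i$. Summing over the trials, the final scores satisfy
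\begin{equation}\label{eq:drift}
\E\sum_{i\in K}w_i=\E\sum_{\text{trials}}\bigl(a\,\ind[C=[N]]-a\,\ind[C=\emptyset]\bigr).
\end{equation}

\paragraph{Other rows rarely retire.}
By the same independence, $w_i$ is a martingale for each $i\notin K$. Its increments have second moment at most $1/N$, so its final value satisfies $\E w_i^2\le T/N=400N^2$. The score of a retired row never changes, so row $i$ retires with probability at most $1/400$. By Markov's inequality, more than $N/4$ rows outside $K$ retire with probability at most $0.01$.

Let $G'$ be the event that $G$ holds and at least $N/2$ rows stay active throughout. Then $\Pr[G']\ge0.88$.

\paragraph{The contradiction.}
Let $T_1$ and $T_0$ count the trials with $C=[N]$ and $C=\emptyset$, respectively. Each has mean $\mu=200N^2$ and variance at most $\mu$. The sum on the right of \eqref{eq:drift} equals $T_1$ on $G'$, and is at least $-T_0$ otherwise. Its expectation is therefore at least
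\[
(0.88\mu-\sqrt\mu)-(0.12\mu+\sqrt\mu)\ge152N^2-29N.
\]
No score exceeds $400N$, so the left side of \eqref{eq:drift} is at most $400N|K|\le100N^2$. This is a contradiction, and thus $S>Nd/2-7=\Omega(d^2/\log d)$.
\end{proof}

\section{Discussion and Open Problems}

Up to polylogarithmic factors, the worst-case cost of making an $M$-bit sketch robust lies between $M^2$ and $M^{5/2}$.

\begin{question}
What is the optimal exponent?
\end{question}

The two bounds share a source: learning one $M$-bit state takes about $M^2$ bits of memory. The algorithm pays this for each of about $\sqrt M$ seeds, whereas the lower bound forces it to be paid only once.

\begin{question}
What is the optimal dependence on $k$ when $2^k\le M$?
\end{question}

In this range \eqref{eq:bos} remains the better general upper bound. Theorem~\ref{thm:lower} shows that a bound linear in $M$ needs a factor of about $2^{k/5}$ at least.

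\begin{question}
Is there a version of Theorem~\ref{thm:main} with update time $\poly(M,\log m)$, or is there a cryptographic obstacle?
\end{question}

\appendix

\section{Algorithms That Are Not Order Invariant}

The following lemma is a version, with weaker parameters, of the theorem of Jiang, Liu, and Yu~\cite{JLY26}, who build on~\cite{HLY19}. We claim no novelty for it. We include a proof along their lines to obtain the exact form needed for Corollary~\ref{cor:general}.

\begin{lemma}\label{lem:linearize}
Under the hypothesis of Corollary~\ref{cor:general}, there is a non-uniform order-invariant algorithm that uses $O(M\log^2(mnM))$ bits and solves the problem with probability $2/3$ on streams of length at most $m$.
\end{lemma}

\begin{proof}
Choose a small constant $c_0$ and then a large constant $C_0$. Set
\[
\zeta=c_0/m,\qquad R=\lceil C_0n\log(mnM)\rceil,\qquad M'=M+\log(100R),
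\]
\[
r_0=\lceil64(M'+1)\rceil,\qquad B=\lceil r_0/\zeta^2\rceil,\qquad q=\lceil r_0/\zeta\rceil.
\]
Write $e(t)=e^{2\pi it}$ and $\hat\nu(\theta)=\E_{y\sim\nu}e(\theta\cdot y)$. For $\theta\in(\mathbb R/\Z)^n$, let $\|\theta\|$ be the largest distance of a coordinate from $0$. Let $\mu$ be the distribution on $\Z^n$ with independent $\mathrm{Binomial}(B,1/2)$ coordinates. Then $|\hat\mu(\theta)|\le e^{-2B\zeta^2}\le e^{-2r_0}$ whenever $\|\theta\|\ge\zeta$.

\paragraph{A noisy stream.}
Let $\|x\|_1\le m$. Feed the given algorithm independent vectors $y_1,\dots,y_R\sim\mu$, followed by $x-\sum_iy_i$, each as a canonical shortest stream. The total length is at most $2RnB+m\le(mnM)^C$.

Let $\omega$ consist of the seed and the states reached after $y_1,\dots,y_R$. Given $\omega$, the $y_i$ are independent, and the law $\nu_i$ of $y_i$ is $\mu$ conditioned on a transition between two given states. There are at most $2^M$ possible next states. So with probability at least $0.99$, all $R$ transitions have probability at least $2^{-M'}$, and then $\nu_i\le2^{M'}\mu$ for all $i$. Fix such an $\omega$, and let $\nu=\nu_1*\dots*\nu_R$.

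\paragraph{The large spectrum has few generators.}
Let $\Gamma=\{\theta:|\hat\nu(\theta)|\ge2^{-R/2}\}$. For $\theta\in\Gamma$, at least half of the indices $i$ satisfy $|\hat\nu_i(\theta)|\ge1/2$. Call a tuple \emph{separated} if each of its nontrivial combinations with coefficients in $\{-1,0,1\}$ has norm at least $\zeta$.

Suppose that $\theta_1,\dots,\theta_{r_0}\in\Gamma$ are separated. By averaging, some $i$ satisfies $\sum_\ell|\hat\nu_i(\theta_\ell)|\ge r_0/4$. Choose phases $\phi_\ell$ such that $\E_{\nu_i}\cos(2\pi\theta_\ell\cdot y+\phi_\ell)=|\hat\nu_i(\theta_\ell)|$, and let
\[
P(y)=\prod_\ell\Bigl(1+\tfrac18\cos(2\pi\theta_\ell\cdot y+\phi_\ell)\Bigr).
\]
Expanding the product gives $\E_\mu P\le1+3^{r_0}e^{-2r_0}\le2$, so $\E_{\nu_i}P\le2^{M'+1}$. However, Jensen's inequality and $\ln(1+z)\ge z-z^2$ for $|z|\le1/8$ give $\E_{\nu_i}P\ge e^{r_0/64}\ge e^{M'+1}$, a contradiction.

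Hence a maximal separated tuple $\theta_1,\dots,\theta_r$ in $\Gamma$ has $r<r_0$. By maximality, every $\theta\in\Gamma$ is within $\zeta$ of a $\{-1,0,1\}$-combination of this tuple. Round the coordinates of each $\theta_\ell$ to multiples of $1/q$, obtaining $\theta_\ell'$. Our sketch is $A(x)=(\theta'_\ell\cdot x\bmod1)_{\ell\le r}$, which takes $O(r_0\log q)$ bits. If $A(v)=0$ and $\|v\|_1\le2m$, then for every $\theta\in\Gamma$ the number $\theta\cdot v$ is within $2m(\zeta+r_0/q)\le4c_0$ of an integer.

\paragraph{Such shifts barely change $\nu$.}
Let $w$ be the trapezoid on $\mathbb R/\Z$ that equals $1$ on $[-4c_0,4c_0]$ and vanishes outside $[-8c_0,8c_0]$. Write $(1-e(t))w(t)=\sum_{\ell\in\Z}\lambda_\ell e(\ell t)$. This function is $O(1)$-Lipschitz and is supported on an interval of length $16c_0$. Parseval's identity for its derivative and Cauchy--Schwarz give $\sum_\ell|\lambda_\ell|=O(\sqrt{c_0})$.

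Let $\nu^v$ denote $\nu$ translated by $v$, for $v$ as above. The function $\nu-\nu^v-\sum_\ell\lambda_\ell\nu^{\ell v}$ has Fourier transform
\[
(1-e(\theta\cdot v))\,(1-w(\theta\cdot v))\,\hat\nu(\theta).
\]
This vanishes on $\Gamma$ and has modulus at most $2^{1-R/2}$ elsewhere. So the function itself has modulus at most $2^{1-R/2}$ at every point. Summing over the supports of $\nu$ and $\nu^v$, we get
\[
\|\nu-\nu^v\|_1\le O(\sqrt{c_0})+2(RB+1)^n\,2^{1-R/2}\le0.01.
\]

\paragraph{Decoding.}
The new seed is $(\omega,Y)$, where $Y\sim\nu$. Given $A(x)$, take the first $x'$ with $\|x'\|_1\le m$ and $A(x')=A(x)$. Feed $x'-Y$ to the given algorithm from the last state in $\omega$, and return its output. For the exceptional values of $\omega$, use an empty sketch and any output.

With $x-Y$ in place of $x'-Y$, this would reproduce the noisy stream, which has frequency vector $x$. The two laws are within $0.01$ of each other, so the output is correct with probability at least $0.9-0.01-0.01$.

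Finally, there are at most $(2n+1)^m$ vectors $x$. By Hoeffding's inequality and a union bound, there is a list of $O(m\log(2n))$ seeds, whose length is a power of two, such that for every $x$ at least $2/3$ of them give a correct output. Hardwire this list, and use an index into it as the seed.
\end{proof}

\section{Missing Proofs}\label{app:missing}

\subsection{Proof of Lemma~\ref{lem:monitor}}

We use two known results about a sample of $r$ independent points and functions with range $[-1,1]$.
\begin{itemize}
\item \textbf{Sparse vector}~\cite[Section~3.6]{DR14}. There is an $(\eps_0,\delta_0)$-differentially private mechanism that compares up to $N$ adaptively chosen sample averages with thresholds, and stops after $L$ answers ``above''. With probability $1-\beta/3$, all its comparisons are correct up to an additive error of $O\bigl(\sqrt{L\log(1/\delta_0)}\log(N/\beta)/(\eps_0r)\bigr)$.
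\item \textbf{Generalization}~\cite[Section~7]{BNSSSU16}. Let $\eps_0<1/3$, $\delta_0<\eps_0/4$, and $r\ge\eps_0^{-2}\log(4\eps_0/\delta_0)$. If a function is output by an $(\eps_0,\delta_0)$-differentially private algorithm, then its sample average is within $O(\eps_0)$ of its expectation, except with probability $\delta_0/\eps_0$.
\end{itemize}
Let $\eps_0$ be a small constant multiple of $\gamma$, and let $\delta_0=\beta\eps_0/(3N)$. Run the sparse vector mechanism with threshold $\theta+\gamma/2$ on the test $(g,\theta)$. Each test is a post-processing of the earlier answers, so the generalization bound applies to it. For the stated $r$, both errors are below $\gamma/4$ on all tests, except with probability $2\beta/3$.

The mechanism stores only a counter and one noisy threshold, and each comparison involves a fresh Laplace variable of scale at least $1/r$. Therefore, representing the averages and the noise with $O(\log(Nr/\beta))$ bits changes some answer with probability at most $\beta/3$. \qed

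\subsection{Proof of Lemma~\ref{lem:raz}}

Raz~\cite[Theorems~1 and~2]{Raz16} proved the following for some constant $c>0$. A read-once branching program of width at most $2^{cd^2}$ that reads at most $2^{cd}$ samples $(y,\langle\kappa,y\rangle)$ outputs $\kappa$ with probability $O(2^{-cd})$.

Given a distinguisher, consider the hybrids in which the first $t$ samples are genuine and the rest are uniform. Let $s$ be its state after $t-1$ genuine samples. Let $p_s(y,b)$ be its acceptance probability from $s$ when the next sample is $(y,b)$ and all later samples are uniform. Put
\[
h_s(y)=\frac{p_s(y,0)-p_s(y,1)}2,\qquad\hat h_s(\kappa)=\E_yh_s(y)(-1)^{\langle\kappa,y\rangle}.
\]
The acceptance probabilities of hybrids $t$ and $t-1$ differ by $\E\hat h_s(\kappa)$.

By Parseval's identity, $\sum_{\kappa'}\hat h_s(\kappa')^2\le1$. So a learner that stops at $s$ can output each $\kappa'$ with probability at least $\hat h_s(\kappa')^2$. It succeeds with probability at least $\E\hat h_s(\kappa)^2\ge(\E\hat h_s(\kappa))^2$, and by averaging its output can be made deterministic. Raz's theorem now bounds the gap between consecutive hybrids by $O(2^{-cd/2})$. Summing over the $\poly(d)$ hybrids proves the lemma. \qed

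\end{document}
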